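\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\title{Losing one's way in a quadrilateral tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study tiling billiards in periodic quadrilateral tilings that cannot be folded. For almost every convex quadrilateral, and also for almost every trapezoid and almost every parallelogram, we prove that the billiard flow is ergodic modulo any lattice of periods. A typical trajectory is then unbounded and has zero asymptotic speed, and its directions are equidistributed. This answers, for typical convex tiles, a problem of Hubert and Paris-Romaskevich, and gives a negative answer to Paris-Romaskevich's question on linear escape in parallelogram tilings. In the first part, we find a deformation of the tile that pushes all trajectories to the same side. In the second part, we use it in an energy estimate that forces invariant functions to be constant.
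\end{abstract}

\maketitle

\begin{center}
\textbf{Introduction, motivation and overview of results.}
\end{center}

\bigskip

A ray of light travels with unit speed through a plane tiled by polygons. At each edge it keeps the normal component of its velocity and reverses the tangential one. This is refraction with coefficient $-1$, and the resulting flow is the \textbf{tiling billiard} of Davis, DiPietro, Rustad and St Laurent \cite{DDRS}. It preserves the Lebesgue measure on $\R^2\times\Sph^1$.

Much of what is known about these systems comes from folding. A periodic tiling by triangles, or by quadrilaterals inscribed in a circle, can be folded flat along its edges, and every trajectory folds into one line. Any quadrilateral tiles the plane, however, and almost none of these tilings can be folded. Our goal is to describe what happens in them.

\section{Dynamics of quadrilateral tiling billiards.}

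Let $Q$ be a convex quadrilateral with vertices $A_0,\dots,A_3$, in counterclockwise order, and angles $\alpha_0,\dots,\alpha_3<\pi$. The half-turns about the midpoints of its sides generate a tiling. Its lattice of periods $\Lambda$ is spanned by the diagonals of $Q$.

\subsection{Known results.}
Put
\[
\sigma:=e^{2i(\alpha_0+\alpha_2)}.
\]
The tile is cyclic exactly when $\sigma=1$. For cyclic quadrilaterals, as for triangles, the signed distance from the trajectory to the circumcenter of the current tile is a first integral, and bounded trajectories are periodic and stable \cite{BDFI,HP,P19}. In triangle tilings, almost every trajectory is periodic or \textbf{linearly escaping}, which means that it goes to infinity at a bounded distance from a line \cite{HP,P19}. The cyclic quadrilateral case is a case of Novikov's problem, and the same typical behavior is reported for it in \cite{P21,P26}. Among the tilings that cannot be folded, the trihexagonal one was understood by Davis and Hooper \cite{DH}. There, a trajectory takes only finitely many directions.

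Hubert and Paris-Romaskevich \cite[\S7.4]{HP} posed the problem of studying general quadrilateral tilings. Paris-Romaskevich asked whether all trajectories in a parallelogram tiling escape linearly \cite[Figure 2]{P19}, and later called this case ``completely obscure'' \cite{P21}. We know of no earlier result on typical trajectories for a typical quadrilateral or parallelogram.

\subsection{Main results.}
Let $\Gr$ be the multiplicative group generated by the numbers $e^{2i\alpha_j}$. We say that the angles are \textbf{generic} if
\begin{itemize}
\item[(G1)] the elements of $\Gr$ are linearly independent over $\Q$;
\item[(G2)] $\sigma\neq1$, and $e^{2i\alpha_0}$ is not an integer power of $\sigma$.
\end{itemize}

\begin{example}
The angles are generic if $e^{i\alpha_0},e^{i\alpha_1},e^{i\alpha_2}$ are algebraically independent. For a trapezoid it is enough that $e^{i\alpha_0}$ and $e^{i\alpha_2}$ are algebraically independent. For a parallelogram it is enough that $e^{i\alpha_0}$ is transcendental.
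\end{example}

Up to similarity, the convex quadrilaterals with given angles form an interval.

\begin{theorem}\label{thm:main}
Fix generic angles. For Lebesgue almost every convex quadrilateral with these angles, the tiling billiard flow on $(\R^2/\Lambda')\times\Sph^1$ is ergodic for every sublattice $\Lambda'\subset\Lambda$ of finite index. In particular, this holds for almost every convex quadrilateral, almost every trapezoid and almost every parallelogram.
\end{theorem}

So the first integral of the cyclic case has no substitute, not even a measurable one. In the plane, both kinds of trajectories that are typical for triangles become negligible.

\begin{theorem}\label{thm:plane}
Let $Q$ satisfy the conclusion of Theorem \ref{thm:main}. Then for almost every trajectory $\delta(t)$ in the plane, the following holds:
\begin{itemize}
\item[1.] its velocity is equidistributed in $\Sph^1$;
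\item[2.] $|\delta(t)|/t\to0$ as $t\to\infty$;
\item[3.] it crosses every line parallel to a nonzero vector of $\Lambda$ at arbitrarily large times.
\end{itemize}
In particular, $\delta$ is neither bounded nor linearly escaping.
\end{theorem}

\section{Families of interval exchanges and energy identities.}

Kerckhoff, Masur and Smillie \cite{KMS} proved that the flow on a translation surface is ergodic in almost every direction. A small turn of the direction pushes all long orbits to the same side, and Minsky and Weiss \cite{MW} isolated this \emph{positivity} as a condition on families of interval exchanges. Turning the direction is of no use for us, since neighbouring tiles push the trajectory to opposite sides. Our first observation is that positivity is restored if one moves the sides of the tile parallel to themselves in a suitable way. This is possible as soon as $\sigma\ne1$.

For generic angles a trajectory has infinitely many available directions, so there is no compact invariant surface to renormalize. Instead, we cut an invariant function off along long bundles of orbits, and we control its transverse derivative by an energy identity. This plan is not ours. To our knowledge, it is that of the recent proof of ergodicity for ordinary billiards in irrational triangles \cite{O}. The identity is a relative of the commutator formula of Pestov and Uhlmann \cite{PU} and of Forni's analysis of translation flows \cite{F}.

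The plan needs a flat geometry, and our family does not have one: some short connections move in the wrong direction (Remark \ref{rem:wrong}). Most of our work goes into showing that they do little harm. We isolate them by cutoffs of conical shape, and estimate the error by the IMS localization trick of spectral theory \cite{S}. None of the results cited in this Section is used in the proofs.

\section{Plan of the article.}

Part I is geometric. We define the deformation in Section \ref{sec:sliding}, show that no connection is persistent in Section \ref{sec:gaps}, and build disjoint tubes around the separatrices in Section \ref{sec:tubes}. Part II is analytic. Section \ref{sec:energy} introduces the tools, Section \ref{sec:estimate} contains the main estimate, and Section \ref{sec:end} finishes the proofs. Part III lists open questions.

\bigskip
\begin{center}
\textbf{Part I.-- Sliding the sides of a quadrilateral}
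\end{center}

\section{A positive family of piecewise translations.}\label{sec:sliding}

\subsection{Wires.}
Indices are taken modulo $4$. The side $j$ is $[A_j,A_{j+1}]$. Denote its unit vector by $u_j$, its outer normal by $n_j=-iu_j$ and its midpoint by $M_j$. Let $R_j$ be the linear reflection that fixes $u_j$, and put
\[
m_j:=u_j\cdot M_j.
\]
The $R_j$ generate a group $\D$. Since $R_jR_{j-1}=e^{-2i\alpha_j}$, its subgroup of rotations is $\Gr$, and $R_3R_2R_1R_0=\sigma$.

The group generated by the half-turns identifies each tile $\theta$ with $Q$ in a unique way. Let $\theta^j$ be the neighbour of $\theta$ across the side $j$. Crossing the sides $0,1,2,3$ in this order is a tour around a vertex, and it leads back to $\theta$. In these charts, a ray that leaves $\theta$ at a point $z$ of the side $j$ with velocity $v$ enters $\theta^j$ at the point $2M_j-z$ with velocity $R_jv$.

Fix $\Lambda'$ and consider tiles modulo $\Lambda'$. A \textbf{wire} is a pair $\omega=(\theta,v)$ with $v\in\Sph^1$. The set of wires carries the finite measure $d\omega$ given by arc length. We freely discard countable $\D$-invariant sets of directions, beginning with the orbits of the directions of the sides.

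A chord of $Q$ with direction $v$ is determined by the number $x=\det(v,z)$, where $z$ is any of its points. It ranges over an interval $I_\omega$. The points $\det(v,A_a)$ are the \textbf{corners} of the wire. The side $j$ is an \textbf{exit} if $v\cdot n_j>0$, and an \textbf{entrance} otherwise. A corner is a \textbf{sink} if its vertex lies between two exits, and a \textbf{source} if it lies between two entrances. The other two corners are the ends of $I_\omega$.

The sinks cut $I_\omega$ into \textbf{branches}, one for each exit. The sources cut it into \textbf{image branches}, one for each entrance. On the branch of the exit $j$, the passage to the next chord is the map
\begin{equation}\label{eq:T}
T(\theta,v,x)=\bigl(\theta^j,\;R_jv,\;x-2(v\cdot n_j)\,m_j\bigr).
\end{equation}
Indeed, for $z=M_j+\mu u_j$ we have
\[
\det(R_jv,M_j-\mu u_j)-\det(v,M_j+\mu u_j)=\det(R_jv-v,M_j)=-2(v\cdot n_j)\,m_j.
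\]
The map $T$ sends each branch onto an image branch and preserves $d\omega\,dx$. The billiard flow is a special flow over $T$, so it is enough to prove that $T$ is ergodic.

\subsection{The deformation.}
From now on the angles are generic and the vectors $u_j$ are fixed.

\begin{lemma}\label{lem:coordinates}
The numbers $m=(m_0,\dots,m_3)$ are linear coordinates on the space of quadruples $(A_j)$ with $A_{j+1}-A_j\in\R u_j$.
\end{lemma}

\begin{proof}
Such a quadruple is given by four lines with prescribed directions, so the space has dimension $4$. If $m_j=0$, then $A_{j+1}=-R_jA_j$. Hence $m=0$ gives $A_0=\sigma A_0$. As $\sigma\neq1$, all the $A_j$ vanish.
\end{proof}

Convex quadrilaterals form an open cone in this space. Let $Q_s$ be the quadrilateral with coordinates $m+s\one$, where $\one=(1,1,1,1)$, and let $T_s$ be its map. By \eqref{eq:T}, on the branch $\beta=(\theta,v,j)$ it has the form
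\begin{equation}\label{eq:shear}
x\longmapsto x+t_\beta-h_\beta s,\qquad h_\beta:=2\,v\cdot n_j\in(0,2].
\end{equation}
Thus all the branches are pushed to the same side.

\begin{lemma}\label{lem:speed}
Let $S$ be a compact interval on which $Q_s$ is convex. There is $c>0$ such that $h_\beta+h_{\beta'}\ge c$ whenever an orbit of $T_s$, $s\in S$, visits $\beta$ and then $\beta'$.
\end{lemma}

\begin{proof}
The second chord has some direction $v$ and joins two distinct sides $j,j'$. We have $h_\beta+h_{\beta'}=2|v\cdot n_j|+2|v\cdot n_{j'}|$. This is bounded below if the two sides are not parallel. If they are parallel, $|v\cdot n_j|$ is at least the distance between their lines divided by the diameter of $Q_s$.
\end{proof}

\section{Connections do not persist.}\label{sec:gaps}

A \textbf{connection} is an orbit that leads from a source to a sink in $n\ge0$ steps. Take two vertices $A_a,A_b$ and a word $j_1\dots j_n$. Put $v_0=v$ and $v_k=R_{j_k}v_{k-1}$. The corresponding \textbf{gap} is the bilinear function
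\[
g(v,m):=\det(v_n,A_b)-\det(v,A_a)+2\sum_{k=1}^n(v_{k-1}\cdot n_{j_k})\,m_{j_k}.
\]
Suppose that an orbit follows this word, starts within $D$ of the corner $a$ and ends within $D'$ of the corner $b$. Then \eqref{eq:T} gives
\begin{equation}\label{eq:gap}
|g(v,m)|\le D+D'.
\end{equation}
A gap is \textbf{nontrivial} if it is not the zero function of $(v,m)$. For example, the length of a branch or of an image branch is the absolute value of a nontrivial gap with $n=0$.

\begin{lemma}\label{lem:gaps}
Suppose that for some direction $v$ the corner $a$ is a source, each $j_k$ is an exit for $v_{k-1}$, and the corner $b$ is a sink for $v_n$. Then the gap is nontrivial.
\end{lemma}

\begin{proof}
For $u\in\D$ consider the following bilinear functions of $(v,m)$:
\[
x(u,a):=\det(uv,A_a),\qquad t(u,j):=-2(uv\cdot n_j)\,m_j.
\]
We have $t(R_ju,j)=-t(u,j)$. By (G1) and Lemma \ref{lem:coordinates}, the functions $t(u,j)$ with $u\in\Gr$ form a basis of a $\Q$-vector space $\mathcal L$.

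Call $(R_au,a+1)$ the successor of the pair $(u,a)$. By \eqref{eq:T},
\[
x(R_au,a+1)-x(u,a)=t(u,a).
\]
Four such steps lead from $(u,0)$ to $(\sigma u,0)=(u\sigma^{\pm1},0)$. The number $\sigma\ne1$ has infinite order by (G1). So the pairs are arranged in bi-infinite \emph{chains}, and the terms $t$ met along a chain are distinct basis vectors, up to sign.

Suppose that the gap is trivial. With $w_k=R_{j_k}\cdots R_{j_1}$, this reads
\begin{equation}\label{eq:trivial}
x(w_n,b)-x(1,a)=\sum_{k=1}^n t(w_{k-1},j_k).
\end{equation}

\textbf{Step 1.} \emph{The pairs $(1,a)$ and $(w_n,b)$ are in the same chain.}
Take $(u,0)$ in the chain of the first pair and $(u',0)$ in the chain of the second. By \eqref{eq:trivial}, the function $X:=x(u',0)-x(u,0)$ belongs to $\mathcal L$. Hence the coefficients of $X(\sigma v,m)-X(v,m)$ have zero sum over each coset of $\langle\sigma\rangle$ in $\Gr$, for each $j$.

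Now $x(u\sigma,0)-x(u,0)$ is a sum of four terms, one for each $j$. Those with $j=0$ and $j=3$ have the form $\pm t(u\sigma^k,0)$ and $\pm t(u\sigma^{l},3)$. The same holds for $u'$. The sums over the cosets can vanish only if
\[
u'\in u\langle\sigma\rangle\cup R_0u\langle\sigma\rangle
\quad\text{and}\quad
u'\in u\langle\sigma\rangle\cup R_3u\langle\sigma\rangle.
\]
By (G2), $R_0R_3\notin\langle\sigma\rangle$. So $u'\in u\langle\sigma\rangle$, as claimed.

\textbf{Step 2.} The two pairs are distinct, since a source is not a sink. The left side of \eqref{eq:trivial} is therefore the sum along a nonempty arc of the chain. Its first term is $t(1,j)$, with $j=a$ or $j=a-1$, and this term has coefficient $1$ on the left.

Evaluate at the given direction $v$ and at $m=\one$. The side $j$ is an entrance, so $t(1,j)>0$. The sides $j_k$ are exits, so every term on the right is negative, and none of them equals $t(1,j)$. Thus $t(1,j)$ has a coefficient $\le0$ on the right, a contradiction.
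\end{proof}

We call $m$ \textbf{regular} if $g(\cdot,m)\not\equiv0$ for every nontrivial gap $g$. This excludes countably many proper subspaces. For a regular $m$, only countably many directions carry a connection.

\begin{remark}\label{rem:wrong}
By Lemma \ref{lem:speed}, the gap of a long connection increases with $s$. For the directional flows on a translation surface, all connections would move in the same way. This fails here. In a parallelogram with sides $l_0,l_1$, one of these lengths grows with $s$ and the other shrinks. So the two diagonals turn in opposite senses, and one of them is a connection with a decreasing gap. Since the orbits of $\D$ are dense in $\Sph^1$, no interval of parameters avoids it.
\end{remark}

\section{Tubes around separatrices.}\label{sec:tubes}

\subsection{Constants.}\label{subs:constants}
Fix a regular $m$ and an interval $S$ as in Lemma \ref{lem:speed}. The corners are affine functions of $s$. Choose $Y\ge2$ such that their slopes are at most $Y-1$ in absolute value. Choose $L$ such that $\sum h_\beta\ge2Y$ over any $L$ consecutive branches of an orbit. Put
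\[
Y':=Y+2L+1,\qquad R:=10Y'.
\]

Let $\Delta_k(v,s)$ be the minimum of $|g(uv,m+s\one)|$ over all nontrivial gaps with $n\le k$ and all products $u$ of at most $k$ reflections $R_j$. This function is uniformly Lipschitz in $s$. Since $m$ is regular, each of these gaps vanishes identically in $v$ for at most one $s$. We replace $S$ by any compact subinterval that avoids these finitely many values for $k=4L$. Then
\begin{equation}\label{eq:measure}
\operatorname{Leb}\{v:\Delta_{4L}(v,s)<\varepsilon\}\le C\varepsilon\qquad(s\in S,\ \varepsilon>0).
\end{equation}

Take an interval $U\subset S$ of length $2\rho\le2$, and shift $s$ so that $U=(-\rho,\rho)$. Constants denoted by $C$ do not depend on $U$. We picture each wire as the region $\{(s,x):s\in U,\ x\in I_\omega(s)\}$. Corners become straight lines, and the maps $T_s$ form one map $T$, which is a shear on each branch.

\subsection{Sectors and strips.}
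A \textbf{sector} $\lambda$ is a sink $p$ together with one of its two sides. Follow the points that are very close to $p$ on this side. After one step they are next to a source or next to an end of a wire. In the second case they lie in one branch, and we continue. The itinerary does not depend on $s$. At each step the slope of the corner drops by $h_\beta$, so a source is reached after $r<L$ steps. The same argument runs backwards. This matches the sides of sinks with the sides of sources.

For a sector $\lambda$ whose sink has direction $v_\lambda$, and for a wire $\omega=(\theta,v)$, put
\[
D_\lambda(s):=\min\Bigl(R\rho,\tfrac1{10}\Delta_{2L}(v_\lambda,s)\Bigr),\qquad
D_\omega(s):=\min\Bigl(R\rho,\tfrac1{10}\Delta_{4L}(v,s)\Bigr).
\]
Then $D_\omega\le D_\lambda$ whenever $\omega$ is within $2L$ steps of the sink. Take the open interval of length $D_\lambda(s)$ adjacent to $p$ on the chosen side. Its images under $T_s^i$, $-L\le i\le r+L$, are the \textbf{levels} of the \textbf{strip} of $\lambda$.

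\begin{lemma}\label{lem:strips}
For every $s\in U$ the following holds:
\begin{itemize}
\item[1.] the levels of a strip are translates of each other. The two strips at a sink stay side by side for $L$ steps backwards, and the two strips at a source do so for $L$ steps forwards;
\item[2.] all the levels of all the strips are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D_\lambda>0$. The branches between the sink and the source have length at least $10D_\lambda$. By Lemma \ref{lem:gaps} and \eqref{eq:gap}, the backward orbit of the sink keeps a distance at least $10D_\lambda$ from all sources for $L$ steps. In the same way, the forward orbit of the source keeps away from all sinks. This gives point 1.

Suppose that two different levels meet. Then some orbit is in level $0$ of $\lambda$ at time $0$, and in level $0$ of $\lambda'$ at a time $n$ with $0\le n\le r+2L$, where $\lambda'\neq\lambda$ if $n=0$. Let $D=\max(D_\lambda,D_{\lambda'})$. If $n<r$, the sink of $\lambda'$ is within $2D$ of another sink or of an end of its wire. But the branches of this wire have length at least $10D$. If $n\ge r$, the gap from the source of $\lambda$ to the sink of $\lambda'$ is at most $2D$ in absolute value, by \eqref{eq:gap}. But it is nontrivial by Lemma \ref{lem:gaps}, so its absolute value is at least $10D$.
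\end{proof}

\subsection{Tubes and cutoffs.}
We now let $s$ vary and group the levels into \textbf{tubes}. Each tube $\tau$ lies in one branch $\beta(\tau)$, along a straight \textbf{axis} of slope at most $Y'$ in absolute value. There are three kinds.
\begin{itemize}
\item Each of the levels $0,\dots,r-1$ of a strip sweeps out a \textbf{corner tube}. Its axis is an edge of the branch.
\item Take a sink $p$ and a backward itinerary of length $L$. The $s\in U$ for which $p$ follows it form an interval $J$. For $s\in J$, the two strips at $p$ sweep out an \textbf{incoming tube} at each of the levels $-L,\dots,-1$.
\item In the same way, a source and a forward itinerary of length $L$ give $L$ \textbf{outgoing tubes}. The first one lies in the wire of the source.
\end{itemize}
The tubes are disjoint, and each branch contains a bounded number of them. For a given sink or source, the intervals $J$ cover $U$ up to finitely many points, once countably many directions are discarded. At an end of $J$ inside $U$ there is a connection. At this point both widths of the tube vanish, and so does $D_\omega$ for every wire on the itinerary. Such a tube ends in a cone.

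A wire and its branches are \textbf{good} if $D_\omega\equiv R\rho$ on $U$, and \textbf{bad} otherwise. Every tube in a good wire extends over all of $U$, with widths $R\rho$. Put $N_\omega:=0$ for a good wire, and for a bad one
\[
N_\omega:=\iint_{U\times U}\min\Bigl(\frac1{D_\omega(s)},\frac1{|s-s'|}\Bigr)\,ds\,ds'.
\]

\begin{lemma}\label{lem:bad}
We have $\int N_\omega\,d\omega\le C\rho^2$.
\end{lemma}

\begin{proof}
A bad wire has $\Delta_{4L}(v,0)\le C\rho$, so bad wires have measure at most $C\rho$ by \eqref{eq:measure}. Fix $s,s'$ and integrate the minimum over the bad wires. Those with $D_\omega(s)=R\rho$ contribute at most $C$. By \eqref{eq:measure}, so do those with $D_\omega(s)<|s-s'|$, and so does each dyadic range of values in between. The total is at most $C(1+\log(2\rho/|s-s'|))$, whose integral over $U\times U$ is at most $C\rho^2$.
\end{proof}

Fix a smooth $\varphi:[0,\infty)\to[0,\pi/2]$, equal to $0$ on $[0,1/2]$ and to $\pi/2$ on $[1,\infty)$. At a point of a tube $\tau$ that belongs to the strip of $\lambda$ and has distance $d$ from the axis in the $x$ direction, put $\vartheta_\tau:=\varphi(d/D_\lambda(s))$. Put $\vartheta_\tau:=\pi/2$ outside the tube. The \textbf{cutoff} of the tube is $a_\tau:=\cos\vartheta_\tau$.

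The same formula, applied to the two strips adjacent to a sink or a source $p$, defines cutoffs $a_p^-$ and $a_p^+$ on its two sides. We write $a_p:=a_p^-+a_p^+$. Along a strip, $T$ carries these cutoffs to each other.

\begin{lemma}\label{lem:modulus}
Let $\tau$ be a tube in the wire $\omega$, and let $|y|\le Y'$. Write $z=(s,x+sy)$ and $z'=(s',x+s'y)$. Then, integrating over the $x$ for which $z,z'\in\beta(\tau)$,
\[
\int\frac{|\vartheta_\tau(z)-\vartheta_\tau(z')|^2}{|s-s'|^2}\,dx\le C\min\Bigl(\frac1{D_\omega(s)},\frac1{|s-s'|}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $t=|s-s'|$. From $z$ to $z'$, the signed distance $d$ to the axis and the widths change by at most $Ct$. If only one of $s,s'$ lies in $J$, then the widths and $D_\omega(s)$ are at most $Ct$. The numerator is then bounded and supported on a set of length $Ct$, which suffices.

Let $s,s'\in J$, where $J=U$ for a corner tube. Then $\vartheta_\tau$ is a sum of at most two terms $\varphi(\max(\pm d,0)/D_\lambda)$, and we treat each separately. If $D_\lambda(s)$ exceeds a large multiple of $t$, the term changes by at most $Ct/D_\lambda(s)$, on a set of length $CD_\lambda(s)$. Otherwise it changes by a bounded amount on a set of length $Ct$. As $D_\omega\le D_\lambda$, the bound follows in both cases.
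\end{proof}

\bigskip
\begin{center}
\textbf{Part II.-- Invariant functions are constant}
\end{center}

\section{Energy and test functions.}\label{sec:energy}

\subsection{Two quadratic forms.}
Consider bounded real functions $F(s,x)$ on $U\times\R$ that have bounded support and are uniformly Lipschitz in $x$. All norms are $L^2$ norms. A pair $(x,y)$ labels the segment $\{(s,x+sy):s\in U\}$, and we write $F_s(x,y):=F(s,x+sy)$. For a bounded weight $w(x,y)$ that vanishes for large $|y|$, put
\begin{align*}
E_w(F,F')&:=\iint w\,\Bigl(\int_U\partial_xF_s\,ds\Bigr)\Bigl(\int_U\partial_xF'_s\,ds\Bigr)\,dx\,dy,\\
B_y(F,F')&:=\mathrm{p.v.}\iint_{U\times U}\frac{ds\,ds'}{s-s'}\int F_s\,\partial_xF'_{s'}\,dx.
\end{align*}
The principal value exists because the Hilbert transform in $s$ is bounded on $L^2$. Both forms are symmetric, and we write $E_w(F)$ for $E_w(F,F)$. This \textbf{energy} increases with $w$, and it is nonnegative when $w\ge0$.

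Fix a smooth nondecreasing function $\Theta(y)$, equal to $0$ for $y\le0$ and to $1$ for $y\ge1$. Put $\B:=\int\Theta'(y)B_y\,dy$.

\begin{lemma}\label{lem:forms}
The following holds:
\begin{itemize}
\item[1.] $B_{y_2}-B_{y_1}=E_w$ for $w=1_{y>y_1}-1_{y>y_2}$;
\item[2.] if $F$ and $F'$ are supported on opposite sides of a line of slope $y_*$, then $\B(F,F')=E_w(F,F')$ for $w=1_{y>y_*}-\Theta(y)$;
\item[3.] $|\B(F,F')|\le\pi\|\partial_xF\|\,\|F'\|$. Moreover, let $w=\chi(x)V(y)$, where $\chi$ is smooth and $V$ has compact support and bounded variation. Then
\[
|E_w(F,F')|\le\pi\Bigl(\sup|\chi|\operatorname{Var}V+\rho\sup|\chi'|\int|V|\Bigr)\|\partial_xF\|\,\|F'\|;
\]
\item[4.] the form $\B$, and the form $E_V$ for a smooth $V(y)$, are equal to
\[
\mathrm{p.v.}\iint_{U\times U}\frac{ds\,ds'}{(s-s')^2}\iint k(y)\,F_s\,F'_{s'}\,dx\,dy,
\]
with $k=\Theta''$ and $k=-V''$ respectively.
\end{itemize}
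\end{lemma}

\begin{proof}
Fix $s\ne s'$ and let $I(y)=\int F_sF'_{s'}\,dx=\int F(s,x+(s-s')y)F'(s',x)\,dx$. Then
\[
\frac{dI}{dy}=-(s-s')\int F_s\,\partial_xF'_{s'}\,dx,\qquad
\frac{d^2I}{dy^2}=-(s-s')^2\int\partial_xF_s\,\partial_xF'_{s'}\,dx.
\]
This gives point 1, and integration by parts in $y$ gives point 4.

In point 2, the functions $F_s(\cdot,y_*)$ and $F'_{s'}(\cdot,y_*)$ live on disjoint half-lines. So $B_{y_*}(F,F')=0$, and we average point 1.

The first bound in point 3 is the $L^2$ bound for the Hilbert transform. For the second one we may assume, by approximation, that $V$ is smooth. The operator $\partial_y-s\partial_x$ kills $\partial_xF_s$ and sends $F'_{s'}$ to $(s'-s)\partial_xF'_{s'}$. Hence
\[
\iint w\,\partial_xF_s\,\partial_xF'_{s'}\,dx\,dy=\frac1{s-s'}\iint(\partial_yw-s\,\partial_xw)\,\partial_xF_s\,F'_{s'}\,dx\,dy.
\]
Apply the bound for the Hilbert transform at each $y$, and integrate in $y$.
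\end{proof}

\subsection{Almost invariant functions.}
Let $\mathcal M$ be the space of triples $(s,\omega,x)$ with $s\in U$ and $x\in I_\omega(s)$. Functions on $\mathcal M$ are extended by zero to all $x\in\R$. A \textbf{test function} is a measurable $G:\mathcal M\to[0,1]$ with two properties. It is uniformly Lipschitz in $x$. For some $\varepsilon>0$, it vanishes at every point whose orbit comes $\varepsilon$-close to a corner within $L$ steps, forwards or backwards.

The second property ensures that the product of $G$ with any of our cutoffs, or with the indicator of a branch, is again uniformly Lipschitz in $x$.

\begin{lemma}\label{lem:test}
Let $f:\mathcal M\to[0,1]$ be measurable and $T$-invariant. There are test functions $G_k$ such that $\|G_k-f\|\to0$ and $\|\partial_x(G_k\circ T-G_k)\|\to0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$, take $n>L$ and put $\varepsilon=\eta/n$. For $z=(s,\omega,x)$, let $d(z)$ be the distance from $x$ to the corners of its wire. Let $\psi(t)=\min(1,\max(0,t-2))$ and
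\[
\Pi_i(z):=\min_{|l-i|\le2n}\psi\bigl(d(T^lz)/\varepsilon\bigr),\qquad 0\le i\le n,
\]
with the value $0$ if this piece of orbit hits a corner. If $\Pi_i(z)>0$, the $2\varepsilon$-neighbourhood of $x$ moves rigidly during all of these steps. It follows that $\Pi_i$ is $\varepsilon^{-1}$-Lipschitz in $x$. It equals $1$ outside a set of measure $Cn\varepsilon=C\eta$.

Let $f^\varepsilon$ be the mean of $f$ over $[x-\varepsilon,x+\varepsilon]$, and consider the test function
\[
P_n:=f^\varepsilon\cdot\frac1n\sum_{i=0}^{n-1}\Pi_i.
\]
We have $\Pi_i\circ T=\Pi_{i+1}$. Also, $f^\varepsilon\circ T=f^\varepsilon$ wherever some $\Pi_i$ is positive. Hence
\[
P_n\circ T-P_n=f^\varepsilon\,(\Pi_n-\Pi_0)/n.
\]
This function is bounded by $1/n$, and its derivative in $x$ is bounded by $3/\eta$. So $\partial_x(P_n\circ T-P_n)$ tends to $0$ weakly in $L^2$.

Along a subsequence, $P_n$ has a weak limit $P$. Since $f^\varepsilon\to f$, we have $\|P-f\|^2\le C\eta$. By Mazur's lemma, some convex combinations $G$ of the $P_n$ satisfy $G\to P$ and $\partial_x(G\circ T-G)\to0$ in norm. These are test functions. It remains to let $\eta\to0$.
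\end{proof}

\section{The main estimate.}\label{sec:estimate}

A shear increases $\B$ by a nonnegative energy. For an invariant function, this gain has to be paid for at the sinks and the sources. We show that they can pay only for the energy inside the tubes. Almost no energy is then left outside.

For a branch $\beta$, put
\[
W_\beta(y):=\Theta(y)-\Theta(y-h_\beta)\ge0,\qquad\text{so that}\quad\int W_\beta\,dy=h_\beta.
\]
Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-2Y',2Y']$ and supported in $[-3Y',3Y']$. The \textbf{window} of an axis or of a corner is the function $\chi((x-x_0)/\rho)$, where $x_0$ is its position at $s=0$. Consider a segment $(x,y)$ with $|y|\le Y'$.
\begin{itemize}
\item[(W1)] If the window is less than $1$ at $x$, the segment stays on one side of the axis.
\item[(W2)] If the window is positive at $x$, the segment stays within $R\rho/2$ of the axis.
\end{itemize}
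Let $\chi_p$ be the window of a corner $p$. For a tube $\tau$, let $\chi_\tau$ be the window of its axis if its wire is good, and let $\chi_\tau\equiv1$ if its wire is bad. In a good branch the axes are at least $R\rho$ apart, so $\chi_\beta:=\sum_{\tau\subset\beta}\chi_\tau\le1$.

A sum over all wires, branches, corners or tubes always includes integration in $d\omega$. Such a sum may be reindexed along the dynamics, because $\D$ preserves arc length.

\begin{proposition}\label{prop:main}
There is a constant $C_\rho$ such that every test function $G$ satisfies
\[
\sum_{\beta\ \mathrm{good}}E_{(1-\chi_\beta)W_\beta}(G1_\beta)\le C\rho^2+C_\rho\,\|\partial_x(G\circ T-G)\|.
\]
\end{proposition}

\begin{proof}
We write $\approx$ and $\lessapprox$ for relations whose errors, once summed, are bounded by an expression of the same form as the right side. By Lemma \ref{lem:bad}, an error $CN_\omega$ on each wire is allowed. Throughout, $z=(s,x+sy)$ and $z'=(s',x+s'y)$ are the two points that appear in point 4 of Lemma \ref{lem:forms}.

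\smallskip
\textbf{Step 1. Transport.} By \eqref{eq:shear}, the shear on $\beta$ sends the segment $(x,y)$ to the segment $(x+t_\beta,y-h_\beta)$. Let $a$ be $1_\beta$, or the cutoff of a tube in $\beta$, and let $a'=a\circ T^{-1}$. The pull-back of $a'G$ differs from $aG$ by $a(G\circ T-G)$, and
\[
\|\partial_x\bigl(a(G\circ T-G)\bigr)\|\le C\|\partial_x(G\circ T-G)\|_{L^2(\beta)}.
\]
For a tube this is the Poincar\'e inequality on each level, since $|\partial_xa|\le C/D_\lambda$ and $G\circ T-G$ vanishes on the axis. By point 3 of Lemma \ref{lem:forms}, we may therefore replace this pull-back by $aG$ in all the forms below. In particular,
\begin{equation}\label{eq:transport}
E_w(a'G)\approx E_{\tilde w}(aG),\qquad\tilde w(x,y)=w(x+t_\beta,\,y-h_\beta).
\end{equation}
In the same way, and by point 1 of that Lemma,
\[
\B(G1_{T\beta})\approx\int\Theta'(y)B_{y+h_\beta}(G1_\beta)\,dy=\B(G1_\beta)+E_{W_\beta}(G1_\beta).
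\]
Let $G_\omega$ be the restriction of $G$ to a wire. Summing over $\beta$, we get
\begin{equation}\label{eq:balance}
\sum_\beta E_{W_\beta}(G1_\beta)\approx
\sum_\omega\Bigl[\B(G_\omega)-\sum_{\beta\subset\omega}\B(G1_\beta)\Bigr]
-\sum_\omega\Bigl[\B(G_\omega)-\sum_{T\beta\subset\omega}\B(G1_{T\beta})\Bigr].
\end{equation}

\smallskip
\textbf{Step 2. The brackets live at the corners.} We claim that the first bracket is equal, up to $CN_\omega$, to the sum of $2\B(a_p^-G,a_p^+G)$ over the sinks $p$ of $\omega$.

By point 4 of Lemma \ref{lem:forms}, the difference is the integral of $(s-s')^{-2}\Theta''(y)G(z)G(z')$ times a bounded factor. This factor vanishes unless a sink separates $z$ from $z'$. In that case both points are within $2Y'|s-s'|$ of the sink, which confines $x$ to a set of length $C|s-s'|$. The factor also vanishes if just one sink $p$ separates the points and $a_p(z)=a_p(z')=1$. This is what happens when $\omega$ is good, and also when $D_\omega(s)$ exceeds a large multiple of $|s-s'|$. The claim follows. The second bracket is treated in the same way, with sources in place of sinks.

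For a corner $p$ of slope $y_p$, put $V_p:=1_{y>y_p}-\Theta(y)$. By point 2 of Lemma \ref{lem:forms} and by (W1), we have $\B(a_p^-G,a_p^+G)=E_{\chi_pV_p}(a_p^-G,a_p^+G)$. So \eqref{eq:balance} becomes
\begin{equation}\label{eq:corners}
\sum_\beta E_{W_\beta}(G1_\beta)\approx\sum_p\pm\Bigl[E_{\chi_pV_p}(a_pG)-E_{\chi_pV_p}(a_p^-G)-E_{\chi_pV_p}(a_p^+G)\Bigr],
\end{equation}
with the sign $+$ for sinks and $-$ for sources.

\smallskip
\textbf{Step 3. The one-sided terms.} Let a sector lead from the sink $p$ to the source $q$ through the branches $\beta_1,\dots,\beta_r$. Put $H_i=h_{\beta_1}+\dots+h_{\beta_i}$, so that $y_q=y_p-H_r$. The sector gives two terms in \eqref{eq:corners}, one at $p$ and one at $q$. Move the second one to $p$ by \eqref{eq:transport}. The total weight is $\chi_p$ times
\[
-V_p(y)+V_q(y-H_r)=\Theta(y)-\Theta(y-H_r)=\sum_{i=1}^rW_{\beta_i}(y-H_{i-1}).
\]
Now move the $i$-th summand to the branch $\beta_i$. If this branch is bad, replace the window by $1$, which can only increase the energy. The two terms together are thus $\lessapprox\sum E_{\chi_\tau W_{\beta(\tau)}}(a_\tau G)$, where $\tau$ runs over the corner tubes of the sector.

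\smallskip
\textbf{Step 4. The two-sided terms.} Let $p$ be a sink. Since $y_p\ge1-Y$, we have $V_p\le V$, where $V(y):=\Theta(y+Y)-\Theta(y)\ge0$. Hence $E_{\chi_pV_p}(a_pG)\le E_{\chi_pV}(a_pG)$.

Take a backward itinerary $\beta_1,\dots,\beta_L$ of $p$, and define $H_i$ as above. Since $H_L\ge Y$,
\begin{equation}\label{eq:cover}
V(y)\le\Theta(y+H_L)-\Theta(y)=\sum_{i=1}^LW_{\beta_i}(y+H_i).
\end{equation}
If $p$ follows one itinerary over all of $U$, then \eqref{eq:cover} and \eqref{eq:transport} give
\begin{equation}\label{eq:incoming}
E_{\chi_pV_p}(a_pG)\lessapprox\sum_\tau E_{\chi_\tau W_{\beta(\tau)}}(a_\tau G),
\end{equation}
where $\tau$ runs over the incoming tubes of $p$.

Suppose now that $p$ has several itineraries. Then its wire $\omega$ and the wires of all its incoming tubes are bad. We replace $\chi_p$ by $1$, and claim that
\[
\Bigl|E_V(a_pG)-\sum_JE_V(1_Ja_pG)\Bigr|\le CN_\omega.
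\]
Indeed, in point 4 of Lemma \ref{lem:forms} only the pairs $s,s'$ from different intervals $J$ contribute. For such a pair, $D_\omega(s)$ and both widths are at most $C|s-s'|$, so $x$ is confined to a set of length $C|s-s'|$. We then apply \eqref{eq:cover} and \eqref{eq:transport} to each $J$, and obtain \eqref{eq:incoming} again.

For a source $q$ we have $-V_q\le\Theta(y)-\Theta(y-Y)$. Along any forward itinerary $\beta_1,\dots,\beta_L$, this is at most $\sum_iW_{\beta_i}(y-H_{i-1})$. The same argument bounds $-E_{\chi_qV_q}(a_qG)$ by the sum over the outgoing tubes of $q$.

Each tube has been used exactly once. Thus \eqref{eq:corners} gives
\begin{equation}\label{eq:final}
\sum_\beta\Bigl[E_{W_\beta}(G1_\beta)-\sum_{\tau\subset\beta}E_{\chi_\tau W_\beta}(a_\tau G)\Bigr]\lessapprox0.
\end{equation}

\smallskip
\textbf{Step 5. Good and bad branches.} Let $\beta$ be good. By (W2), $a_\tau G=G1_\beta$ on every segment on which $\chi_\tau W_\beta>0$. So the bracket in \eqref{eq:final} is exactly $E_{(1-\chi_\beta)W_\beta}(G1_\beta)$.

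Let $\beta$ be bad, and put $a_0:=1_\beta\prod_{\tau\subset\beta}\sin\vartheta_\tau$. The tubes are disjoint, so $\Psi:=(a_0,(a_\tau)_{\tau\subset\beta})$ is a unit vector at each point of $\beta$. By point 4 of Lemma \ref{lem:forms}, the quantity
\[
E_{W_\beta}(G1_\beta)-E_{W_\beta}(a_0G)-\sum_{\tau\subset\beta}E_{W_\beta}(a_\tau G)
\]
is the integral, over $z,z'\in\beta$, of $-(s-s')^{-2}W_\beta''(y)G(z)G(z')$ times
\[
1-\Psi(z)\cdot\Psi(z')=\tfrac12|\Psi(z)-\Psi(z')|^2\le C\sum_{\tau\subset\beta}|\vartheta_\tau(z)-\vartheta_\tau(z')|^2.
\]
By Lemma \ref{lem:modulus}, its absolute value is at most $CN_\omega$. Since $E_{W_\beta}(a_0G)\ge0$, the bracket in \eqref{eq:final} is at least $-CN_\omega$. Bad branches may therefore be dropped from \eqref{eq:final}, which finishes the proof.
\end{proof}

\section{Ergodicity and its consequences.}\label{sec:end}

\subsection{Proof of Theorem \ref{thm:main}.}
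Take $m$ and $S$ as in paragraph \ref{subs:constants}. Let $f(s,\omega,x)$, $s\in S$, be a measurable invariant function with values in $\{0,1\}$. We first show that $f(s,\cdot)$ is almost everywhere constant, for almost every $s$.

Almost every interior point $s$ of $S$ is a Lebesgue point of the map $s\mapsto f(s,\cdot)\in L^2$ and has $m+s\one$ regular. Take such a point as the origin, and put $f_0=f(0,\cdot)$.

\smallskip
\textbf{Step 1. The function $f_0$ is piecewise constant on wires.} Consider the corners of $T_0$, the first $L$ preimages of its sinks and the first $L$ images of its sources. They form a finite set $Z_\omega$ in each wire. Take $\varepsilon>0$ and a bounded function $\xi(\omega,x)$, smooth in $x$ with bounded derivative, supported where
\[
x\in I_\omega(0),\qquad\Delta_{4L}(v,0)\ge\varepsilon,\qquad\operatorname{dist}(x,Z_\omega)\ge\varepsilon.
\]
Let $\rho$ be small. On the support of $\xi$ the wires are then good, the windows vanish, and the segments $(x,y)$ with $|y|\le Y'$ stay in their branches.

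Take the functions $G_k$ of Lemma \ref{lem:test}. Integrate by parts in $x$, and apply the Cauchy--Schwarz inequality and Proposition \ref{prop:main}. As $k\to\infty$, we get
\[
\Bigl|\sum_\beta\int_{x\in\beta}\int W_\beta(y)\,\partial_x\xi\int_Uf(s,\omega,x+sy)\,ds\,dy\,dx\Bigr|\le C\rho\,\|\xi\|.
\]
Divide by $2\rho$ and let $\rho\to0$. Since $0$ is a Lebesgue point,
\[
\Bigl|\sum_\beta h_\beta\int_\beta f_0\,\partial_x\xi\,dx\Bigr|\le C\|\xi\|.
\]
The constant does not depend on $\varepsilon$. So $h_\beta\,\partial_xf_0$ is an $L^2$ function away from the sets $Z_\omega$. On almost every wire, $f_0$ thus agrees almost everywhere with a function that is continuous between consecutive points of $Z_\omega$. As $f_0$ takes only two values, it is constant between these points.

\smallskip
\textbf{Step 2. There are no jumps.} For almost every $v$, Step 1 applies to all the wires with directions in $\D v$, and these wires carry no connection. Suppose that $f_0$ jumps at an interior point of one of them. This point is a preimage of a sink or an image of a source, of order at most $L$. The two cases are symmetric, so take the first.

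The backward orbit of the sink never meets a source. Hence $T_0^{-1}$ is a translation near each of its points, and by invariance $f_0$ jumps at the preimage of order $L+1$. This point is not in $Z_\omega$: it reaches a sink only after $L+1$ steps, and it is not on the orbit of a source. We have a contradiction. Therefore $f_0=f_0(\theta,v)$.

\smallskip
\textbf{Step 3. A tour around a vertex.} Invariance gives $f_0(\theta,v)=f_0(\theta^j,R_jv)$ for every $j$, because $j$ is an exit for one of these two wires. Going around a vertex, we get $f_0(\theta,v)=f_0(\theta,\sigma v)$. The rotation $\sigma$ has infinite order, so $f_0$ does not depend on $v$. Then it does not depend on $\theta$ either.

\smallskip
\textbf{Step 4. Conclusion.} Choose a countable family of continuous compactly supported functions of $(\omega,x)$ that is dense in $L^1$. For each of them and each rational $c$, consider the set where the upper limit of its Birkhoff averages exceeds $c$. This set is invariant, and it is measurable jointly in the point and the parameters. By the previous steps, for almost every $s\in S$ all these sets are null or conull. So $T_s$ is ergodic.

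Countably many intervals $S$ cover almost all the convex quadrilaterals on the line $m+\R\one$, and almost every $m$ is regular. By Fubini's theorem, $T$ is ergodic for almost every $m$ in the cone of convex quadrilaterals. There are countably many sublattices, and ergodicity is unchanged by translations and dilations of $Q$. This proves the first statement. The second follows from the Example and Fubini's theorem. \qed

\subsection{Proof of Theorem \ref{thm:plane}.}
Points 1 and 2 follow from Birkhoff's theorem, since the velocity has mean zero.

For point 3, take a linear form $\ell$ with $\ell(\Lambda)=\Z$. There are countably many of them, so it suffices to show that $\ell(\delta(t))$ is almost surely unbounded above for $t\geq0$. Two adjacent tiles form a fundamental domain, and this gives each tile of the plane an index $\nu\in\Lambda$. Let $\phi$ be the change of $\ell(\nu)$ in one step. It is a bounded integer function on the phase space modulo $\Lambda$. By point 2, its Birkhoff sums $\phi_n$ are $o(n)$.

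Suppose that $\Phi:=\sup_{n\ge0}\phi_n$ is finite on a set of positive measure, and hence almost everywhere. The function $\Phi-\Phi\circ T-\phi$ is nonnegative, and its Birkhoff sums are at most $\Phi-\phi_n=o(n)$. So it vanishes almost everywhere. The parity of $\ell(\nu)+\Phi$ is then an invariant function modulo the sublattice on which $\ell$ is even. It is not constant, because the other translations of $\Lambda$ change it. This contradicts ergodicity and proves point 3.

Finally, suppose that such a trajectory stays near a line. It crosses a transverse line of lattice direction at arbitrarily large times, so it does not go to infinity. \qed

\bigskip
\begin{center}
\textbf{Part III.-- Generalizations and open questions.}
\end{center}

\section{What is left to understand.}

\subsection{Exceptional tiles.}
We integrate over the shape of the tile, so the proof does not exhibit any particular ergodic quadrilateral. It also leaves out non-convex tiles. Apart from $\sigma\ne1$, the genericity of the angles is used only in Lemma \ref{lem:gaps} and to know that $\sigma$ has infinite order.

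\smallskip
\textbf{Question.} Is the billiard ergodic modulo $\Lambda$ for every quadrilateral with $\alpha_0+\alpha_2\notin\pi\Q$?

\subsection{Dynamics in the plane.}
Ergodicity on all finite covers of the torus does not decide whether trajectories come back in the plane.

\smallskip
\textbf{Problem.} Is the billiard in a typical quadrilateral tiling recurrent? How fast does $|\delta(t)|$ grow, and is the answer the same for parallelograms?

\end{document}
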